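\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{\bf Remark}[section]

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Character sums of polynomials in short intervals]{Character sums of polynomials in short intervals, and applications to bilinear forms}
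\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound character sums with arbitrary squarefree polynomial arguments modulo a prime $p$, over intervals far shorter than the P\'olya--Vinogradov length $p^{1/2}$. If $f$ has degree $g$, then every interval of length at least $C(\varepsilon)gp^{1/3}$ contains a proportion at least $\frac14-\varepsilon$ of integers $n$ for which $f(n)$ is a quadratic residue, and likewise for non-residues. The saving over the trivial bound is a constant factor. The proof is a determinant version of Stepanov's method. As applications, we estimate bilinear forms and sums against multiplicative functions in the same range.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Backgrounds}
Let $p$ be an odd prime, $\chi$ a non-trivial multiplicative character of $\bF_p$, and $f\in\bF_p[X]$ a polynomial of degree $g\geq1$. Throughout, $I$ is a set of $N$ consecutive integers with $1\leq N\leq p$, and $\chi_2$ is the Legendre symbol. The distribution of $f(n)$ among the power residue classes is governed by the sums
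\[
S(\chi,f;I)=\sum_{n\in I}\chi(f(n)).
\]
If $f$ is squarefree, completion and Weil's theorem give
\begin{equation}\label{eq:PV}
S(\chi,f;I)\ll gp^{\frac12}\log p;
\end{equation}
see \cite[Chapters 11 and 12]{IK04}. It is an old problem to improve on the trivial bound $N$ when $N\leq p^{\frac12}$, or merely to show that $\chi_2(f(n))$ changes sign on every such interval. We refer to Chang \cite{Ch10} for a survey of questions of this kind. Let us recall what is known.

\begin{itemize}
\item For linear $f$, Burgess \cite{Bu62} saved a power of $p$ as soon as $N>p^{\frac14+\varepsilon}$. For a fixed non-square $f\in\bZ[X]$ which splits into linear factors over $\bQ$, he later showed that $\chi_2(f(n))$ changes sign on intervals of this length \cite{Bu67}.

\item For general $f$ of bounded degree, Fouvry, Kowalski, Michel, Raju, Rivat and Soundararajan \cite{FKMRRS17} refined \eqref{eq:PV} and obtained cancellation whenever $N/p^{\frac12}\to\infty$.

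\item Much shorter sums can be treated when the modulus has only small prime factors, as in Graham and Ringrose \cite{GR90}. That method has no counterpart for a prime modulus.

\item A related barrier concerns sets $A,B$ with $\chi$ constant on $A+B$. Hanson and Petridis \cite{HP21} applied Stepanov's method \cite{St69} to this problem. Very recently Cochrane \cite{Co26} went below the square root, proving that $\min\{|A|,|B|\}\ll p^{\frac25}$. His theorem concerns a linear argument, and allows no exceptional pair with $a+b\neq0$.
\end{itemize}

As far as we know, no non-trivial bound valid for all primes and all intervals of length $o(p^{\frac12})$ was available for $f=X^2+1$, or for $f=X(X+a)$ with unrestricted $a\in\bF_p^\times$.

\subsection{Main results}
We lower the exponent from $\frac12$ to $\frac13$. Nothing is assumed about the coefficients of $f$, its factorization, or the position of the interval.

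\begin{theorem}\label{thm:main}
Let $f\in\bF_p[X]$ be squarefree of degree $g\geq1$. For every non-trivial $\chi$ and every $\xi\in\bC^\times$, we have
\[
|\{n\in I:\chi(f(n))=\xi\}|\leq\frac34N+O\big(g^{\frac35}N^{\frac25}p^{\frac15}\big),
\]
where the implied constant is absolute.
\end{theorem}

For the Legendre symbol this takes the following form.

\begin{corollary}\label{coro:Legendre}
Suppose that $f\in\bF_p[X]$ has degree $g$ and is not a constant multiple of a square. Then
\[
|S(\chi_2,f;I)|\leq\frac12N+O\big(g^{\frac35}N^{\frac25}p^{\frac15}\big).
\]
Moreover, there is an absolute constant $C$ such that, for $0<\varepsilon<\frac14$ and
\[
N\geq C\varepsilon^{-\frac53}gp^{\frac13},
\]
each of the values $1$ and $-1$ is taken by $\chi_2(f(n))$ for at least $(\frac14-\varepsilon)N$ integers $n\in I$.
\end{corollary}

In particular, $\chi_2(f(n))$ changes sign on every interval of length $C'gp^{\frac13}\leq p$, with $C'$ absolute. Taking $f=(X+a)(X+b)$, we see that two distinct shifts of the Legendre sequence agree in at least $24\%$ of the places of any window of length $C''p^{\frac13}\leq p$, and disagree in at least $24\%$.

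We stress that the saving is a constant factor. We do not prove that $S(\chi,f;I)=o(N)$ below $p^{\frac12}$; Remark \ref{rem:limit} explains where the argument stops.

The proof constructs a determinant $\Delta(T)$ from the multiplication by a large power of $f(x+y+T)$ in a finite-dimensional algebra. If $\chi(f(n))$ is mostly constant near $c$, then $\Delta$ has a zero of high order at $T=c$. This comes from two successive Taylor expansions. The first has length $E$, of size about $N/g$, and costs only degree in $x$. It enlarges the degree available in $y$ by a factor $E$, which pays for a second expansion of length $E^2$. Comparing the zeros of $\Delta$ with its degree gives $NE^2\ll gp$, whence the exponent $\frac13$.

Expanding a large power around the points where its value is known goes back to Stepanov. From Cochrane \cite[Section 3]{Co26} we take the use of low-degree multipliers, and the device of differentiating one relation to obtain many others, whose independence is seen from their poles. The exceptional values of $n$ are removed by an error-locating polynomial, as in the decoding method of Welch and Berlekamp \cite{WB86}.

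\subsection{Bilinear forms and multiplicative functions}
Let $\cM\subseteq\bF_p^\times$ be non-empty. For complex coefficients $\boldsymbol\alpha=(\alpha_m)$ and $\boldsymbol\beta=(\beta_n)$, put
\[
\cB=\sum_{m\in\cM}\sum_{n\in I}\alpha_m\beta_n\chi_2(f(mn)).
\]
For general $f$, the completion method requires $N>p^{\frac12}$; compare \cite[Theorem 1.17]{FKM14}. For $f=X+a$ and initial intervals, Karatsuba's work on shifted primes \cite{Ka70} reaches $|\cM|N>p^{\frac12+\varepsilon}$. Since Corollary \ref{coro:Legendre} is uniform in $f$, it gives a non-trivial bound when the total number of terms is only a large multiple of $p^{\frac13}$.

\begin{theorem}\label{thm:bilinear}
Let $f\in\bF_p[X]$ be squarefree of degree $g$, with a non-zero root in $\overline{\bF}_p$. Then
\[
|\cB|\leq\|\boldsymbol\alpha\|_2\|\boldsymbol\beta\|_2(|\cM|N)^{\frac12}\Big\{\frac12+\frac{g}{|\cM|}+O\Big(\Big(\frac{g^3p}{N^3}\Big)^{\frac15}\Big)\Big\}^{\frac12},
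\]
where the implied constant is absolute.
\end{theorem}

Sums with multiplicative coefficients have been estimated for $N>p^{\frac12+\varepsilon}$; see Gong and Jia \cite{GJ15} for shifted characters, and Korolev and Shparlinski \cite{KS20} for the M\"obius function against general trace functions. Below that range we have the following.

\begin{theorem}\label{thm:multiplicative}
Let $f$ be as in Theorem $\ref{thm:bilinear}$, and let $\varepsilon>0$. There is a constant $C(\varepsilon,g)$ such that
\[
\Big|\sum_{n\leq N}\nu(n)\chi_2(f(n))\Big|\leq\Big(\frac1{\sqrt2}+\varepsilon\Big)N
\]
for every multiplicative function $\nu$ with $|\nu|\leq1$, provided that $C(\varepsilon,g)p^{\frac13}\leq N\leq p$.
\end{theorem}

Section \ref{sec:setup} defines the linear map on which the proof rests and states its two main properties. These are established in Sections \ref{sec:injective} and \ref{sec:zeros}, the latter of which also completes the proof of Theorem \ref{thm:main} and its corollary. The applications are treated in Section \ref{sec:applications}.

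\section{An auxiliary linear map}\label{sec:setup}

We write $\bF=\overline{\bF}_p$ and $\bK=\bF(T)$. In Sections \ref{sec:setup} and \ref{sec:injective}, and in the proof of Theorem \ref{thm:main}, $f$ is squarefree of degree $g\geq1$.

\subsection{Two elementary lemmas}
The first lemma says that translating a power of $f$ costs a degree which does not depend on the exponent.

\begin{lemma}\label{lm:Taylor}
For integers $s\geq0$ and $m\geq1$, there is $\Omega_m\in\bF_p[X,Z]$, depending also on $s$, such that $\deg_X\Omega_m\leq gm$ and
\[
f(X+Z)^s\,\Omega_m(X,Z)\equiv f(X)^{s+m}\pmod{Z^m}.
\]
\end{lemma}

\begin{proof}
In $\bZ[A,D]$, the binomial series gives
\[
(A+D)^s\sum_{0\leq j<m}\binom{-s}{j}A^{m-j}D^j\equiv A^{s+m}\pmod{D^m}.
\]
Substitute $A=f(X)$ and $D=f(X+Z)-f(X)$. Both have degree at most $g$ in $X$, and $Z$ divides $D$.
\end{proof}

\begin{lemma}\label{lm:determinant}
Let $\Psi$ be a matrix over $\bF[T]$ with $D$ columns and rank $D$, whose entries have degree at most $\delta$. Suppose that for each $c\in\bF_p$ there is a subspace $W_c\subseteq\bF^D$ such that $\Psi w\equiv0\pmod{(T-c)^m}$ for all $w\in W_c$. Then
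\[
m\sum_{c\in\bF_p}\dim W_c\leq\delta D.
\]
\end{lemma}

\begin{proof}
Fix a non-zero $D\times D$ minor $\Delta(T)$. Its degree is at most $\delta D$. Passing to a basis of $\bF^D$ which extends a basis of $W_c$ multiplies $\Delta$ by a non-zero constant, and makes $\dim W_c$ columns divisible by $(T-c)^m$. Hence $\Delta$ vanishes at $c$ to order at least $m\dim W_c$.
\end{proof}

\subsection{The construction}
Let $k,E,t$ be positive integers, and put
\[
H=2kgE,\qquad h=(k-1)gE,\qquad s=t-E,\qquad r=s+E^2.
\]
We assume that
\begin{equation}\label{eq:conditions}
k\geq3,\qquad E\geq2k,\qquad 8k^2E^2\leq p,\qquad H\leq p,\qquad \frac p4\leq t\leq\frac p2.
\end{equation}
It follows that
\begin{equation}\label{eq:consequences}
s>0,\qquad r\geq2k^2E^2,\qquad r+kE^2<p,\qquad h+g<H\leq gE^2.
\end{equation}

Let $\cH=\{0,1,\dots,H-1\}\subseteq\bF_p$ and $\Pi(X)=\prod_{a\in\cH}(X-a)$. We work in the algebra
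\[
R=\bF[x,y]/\big(\Pi(x),\,\Pi(y)^E\big),
\]
which has the basis $x^iy^j$ with $0\leq i<H$ and $0\leq j<HE$. Denote by $U_m$ the span of the basis elements with $i<m$, and by $V_m$ the span of those with $j<m$. Reduction modulo $\Pi(x)$ does not raise the degree in $y$, and reduction modulo $\Pi(y)^E$ does not raise the degree in $x$.

By the Chinese remainder theorem, the substitutions $x=a$, $y=b+z$ give an isomorphism
\begin{equation}\label{eq:CRT}
R\simeq\prod_{(a,b)\in\cH^2}\bF[z]/(z^E).
\end{equation}
Applying that theorem in $y$ alone, we see that $\Lambda\in U_m$ if and only if, for each $b\in\cH$, the map $a\mapsto\Lambda(a,b+z)$ is given by a polynomial of degree less than $m$ over $\bF[z]/(z^E)$.

Our object is the $\bF[T]$-linear map
\[
\Psi:U_h\otimes\bF[T]\longrightarrow(R/V_{hE})\otimes\bF[T],\qquad \Lambda\longmapsto f(x+y+T)^r\Lambda.
\]
In the monomial bases, its matrix has $hHE\leq\frac12EH^2$ columns, and its entries have degree at most $gr\leq gp$.

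\begin{proposition}\label{prop:injective}
Under \eqref{eq:conditions}, the map $\Psi$ is injective.
\end{proposition}

Fix $\zeta\in\bF_p^\times$. For $c\in\bF_p$, put
\[
\rho(c)=\frac1{H^2}\,|\{(a,b)\in\cH^2:f(a+b+c)^t\neq\zeta\}|.
\]

\begin{proposition}\label{prop:zeros}
Under \eqref{eq:conditions}, for each $c\in\bF_p$ there is a subspace $W_c\subseteq U_h$ with
\[
\dim W_c\geq EH^2\Big(\frac14-\frac1k-\rho(c)\Big),
\]
such that $\Psi(\Lambda)\equiv0\pmod{(T-c)^{E^2}}$ for all $\Lambda\in W_c$.
\end{proposition}

\section{Proof of Proposition \ref{prop:injective}: Non-vanishing}\label{sec:injective}

Suppose that $\Lambda\in U_h\otimes\bK$ is non-zero and that
\[
P=f(x+y+T)^r\Lambda\in V_{hE}\otimes\bK.
\]
We shall produce from $\Lambda$ more linearly independent elements than there is room for.

Regard $P$ as a polynomial over $\bK$ with $\deg_xP<H$ and $\deg_yP<hE$. Since $f(a+b+T)\neq0$ in $\bK$, the isomorphism \eqref{eq:CRT} shows that $f(x+y+T)$ is a unit of $R\otimes\bK$. Hence $P\neq0$, and the set
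\[
\cA=\{a\in\cH:P(a,y)\neq0\}
\]
is non-empty. For $a\in\cH$, put
\[
f_a=f(a+y+T),\qquad \phi_a=P(a,y)f_a^{-r}\in\bK(y).
\]
The denominator is prime to $\Pi(y)$, and $\phi_a$ reduces to $\Lambda(a,y)$ modulo $\Pi(y)^E$. The derivation $\partial=\partial/\partial T$, with $x,y$ held fixed, commutes with this reduction and preserves $U_h\otimes\bK$. By induction on $j$,
\begin{equation}\label{eq:derivative}
\partial^j\phi_a=P_{a,j}f_a^{-r-j},\qquad P_{a,j}\in\bK[y],\qquad \deg_yP_{a,j}<hE+gj.
\end{equation}

\subsection{Poles of the derivatives}
Let $\cS$ be the set of pairs $(a,\gamma)$, with $a\in\cA$ and $\gamma\in\bF$ a root of $f$, such that $\phi_a$ has a pole at $y=\gamma-a-T$. If $a\in\cA$ and there is no pole at this point, then $P(a,y)$ vanishes there to order at least $r$. For a given $a$, this happens for at most
\[
\frac{hE}{r}\leq\frac{kgE^2}{2k^2E^2}=\frac{g}{2k}
\]
of the $g$ distinct roots $\gamma$. Therefore
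\begin{equation}\label{eq:manypoles}
|\cS|\geq g|\cA|\Big(1-\frac1{2k}\Big).
\end{equation}

Put $J=kE^2$. Let $(a,\gamma)\in\cS$ and $w=y+T+a-\gamma$. Since $f$ is squarefree, the order $e$ of the pole of $\phi_a$ at $w=0$ satisfies $1\leq e\leq r$. The local ring $\bK[y]_{(w)}$ is stable under $\partial$, and $\partial w=1$. By \eqref{eq:consequences}, none of $e,e+1,\dots,e+J-1$ is divisible by $p$. It follows that
\begin{equation}\label{eq:poleorder}
\partial^j\phi_a\ \text{has a pole of order exactly}\ e+j\ \text{at}\ w=0\qquad(0\leq j<J).
\end{equation}

\subsection{Linear independence}
For $\sigma=(a,\gamma)\in\cS$, define
\[
Q_\sigma(x,y)=\prod_{\substack{f(\gamma')=0\\ \gamma'\neq\gamma}}(x+y+T-\gamma')\prod_{\substack{a'\in\cH\\ a'\neq a}}(y+T+a'-\gamma).
\]
Among the points $(x,y)=(a',\gamma'-a'-T)$ with $a'\in\cH$ and $f(\gamma')=0$, this polynomial is non-zero precisely at the one with $(a',\gamma')=(a,\gamma)$. Also,
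\[
\deg_xQ_\sigma\leq g-1,\qquad \deg_yQ_\sigma\leq g+H-2.
\]

\begin{lemma}\label{lm:independence}
The elements $Q_\sigma\partial^j\Lambda$ of $R\otimes\bK$, with $\sigma\in\cS$ and $0\leq j<J$, are linearly independent over $\bK$.
\end{lemma}

\begin{proof}
Suppose that $\sum_{\sigma,j}\lambda_{\sigma,j}Q_\sigma\partial^j\Lambda=0$, with coefficients not all zero. Choose $\lambda_{\sigma_0,j_0}\neq0$ with $j_0$ maximal, write $\sigma_0=(a,\gamma)$, and consider
\[
\psi=\sum_{\sigma,j}\lambda_{\sigma,j}Q_\sigma(a,y)\,\partial^j\phi_a\in\bK(y).
\]
By \eqref{eq:derivative} and \eqref{eq:consequences}, $f_a^{r+J-1}\psi$ is a polynomial in $y$ of degree less than
\[
H+hE+gJ\leq gE^2+(k-1)gE^2+kgE^2=HE.
\]
Setting $x=a$ in the assumed relation shows that this polynomial is divisible by $\Pi(y)^E$, which has degree $HE$. Hence $\psi=0$.

Now consider the point $y=\gamma-a-T$. By \eqref{eq:poleorder}, the term of index $(\sigma_0,j_0)$ has a pole of order exactly $e+j_0$ there. The terms with $j<j_0$ have poles of smaller order. So do the other terms with $j=j_0$, because $Q_\sigma(a,y)$ vanishes at this point for $\sigma\neq\sigma_0$. Thus $\psi\neq0$, a contradiction.
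\end{proof}

\subsection{Comparing dimensions}
The elements in Lemma \ref{lm:independence} lie in $U_{h+g}\otimes\bK$, and they vanish at $x=a$ for every $a\in\cH\setminus\cA$. Thus each of their $HE$ coefficients with respect to $y$ is a polynomial in $x$ of degree less than $h+g$, with $H-|\cA|$ prescribed zeros. This gives
\[
J|\cS|\leq HE\max\{0,\,h+g-H+|\cA|\}\leq E(h+g)|\cA|,
\]
where the second inequality follows from $(H-|\cA|)(H-h-g)\geq0$. Inserting \eqref{eq:manypoles} and dividing by $g|\cA|$, we find
\[
\Big(k-\frac12\Big)E^2\leq(k-1)E^2+E.
\]
Hence $E\leq2$, contrary to \eqref{eq:conditions}. This proves Proposition \ref{prop:injective}.

\section{Proof of Theorem \ref{thm:main}: Counting zeros}\label{sec:zeros}

\subsection{Proof of Proposition \ref{prop:zeros}}
Fix $c\in\bF_p$. Let $\cG$ be the space of polynomials $G\in\bF[x,y]$ with
\[
\deg_xG<(k-2)gE,\qquad \deg_yG<(k-2)gE^2,
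\]
such that $G(a,b+z)\equiv0\pmod{z^E}$ for all $(a,b)\in\cH^2$ with $f(a+b+c)^t\neq\zeta$. Each such pair imposes $E$ linear conditions. Since $(k-2)gE=(\frac12-\frac1k)H$, we have
\begin{equation}\label{eq:dimG}
\dim\cG\geq EH^2\Big\{\Big(\frac12-\frac1k\Big)^2-\rho(c)\Big\}\geq EH^2\Big(\frac14-\frac1k-\rho(c)\Big).
\end{equation}
By construction, for $G\in\cG$ and for \emph{every} $(a,b)\in\cH^2$,
\begin{equation}\label{eq:locator}
f(a+b+c)^t\,G(a,b+z)\equiv\zeta\,G(a,b+z)\pmod{z^E}.
\end{equation}

We apply Lemma \ref{lm:Taylor} twice, both times with $s=t-E$. First take $m=E$. Using \eqref{eq:CRT}, define $\Lambda_G\in R$ by
\[
\Lambda_G(a,b+z)=G(a,b+z)\,\Omega_E(a+b+c,z)\qquad((a,b)\in\cH^2).
\]
For fixed $b$, the right side is a polynomial in $a$ of degree less than $(k-2)gE+gE=h$. Hence $\Lambda_G\in U_h$. Lemma \ref{lm:Taylor} and \eqref{eq:locator} give
\[
f(a+b+c+z)^s\Lambda_G(a,b+z)\equiv\zeta\,G(a,b+z)\pmod{z^E}
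\]
for all $(a,b)\in\cH^2$. In other words,
\begin{equation}\label{eq:firststep}
f(x+y+c)^s\Lambda_G=\zeta G\quad\text{in }R.
\end{equation}
The degree bounds show that $\cG$ embeds in $R$, so the linear map $G\mapsto\Lambda_G$ is injective. Let $W_c$ be its image. By \eqref{eq:dimG}, it has the required dimension.

Next take $m=E^2$, $X=x+y+T$ and $Z=c-T$ in Lemma \ref{lm:Taylor}. Since $r=s+E^2$, multiplying by $\Lambda_G$ and using \eqref{eq:firststep} yields
\[
f(x+y+T)^r\Lambda_G\equiv\zeta\,G(x,y)\,\Omega_{E^2}(x+y+T,c-T)\pmod{(T-c)^{E^2}}
\]
in $R\otimes\bF[T]$. The right side has degree in $y$ less than $(k-2)gE^2+gE^2=hE$, so it lies in $V_{hE}\otimes\bF[T]$. Thus $\Psi(\Lambda_G)\equiv0\pmod{(T-c)^{E^2}}$, which proves Proposition \ref{prop:zeros}.

\subsection{The basic inequality}
Combining Propositions \ref{prop:injective} and \ref{prop:zeros} with Lemma \ref{lm:determinant}, we obtain
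\[
E^2\sum_{c\in\bF_p}\dim W_c\leq gp\cdot\frac{EH^2}{2}.
\]
The elements of $I$ are distinct modulo $p$. Keeping only these values of $c$, we get
\[
\sum_{c\in I}\Big(\frac14-\frac1k-\rho(c)\Big)\leq\frac{gp}{2E^2}.
\]
Let $N_\zeta$ be the number of $n\in I$ with $f(n)^t=\zeta$. For $0\leq a,b<H$, the interval $I+a+b$ has at most $2H$ elements outside $I$. Hence $\sum_{c\in I}\rho(c)\leq N-N_\zeta+2H$. We conclude that, under \eqref{eq:conditions},
\begin{equation}\label{eq:basic}
N_\zeta\leq\frac34N+\frac Nk+4kgE+\frac{gp}{2E^2}.
\end{equation}

\subsection{Choice of parameters}
Let $d\geq2$ be the order of $\chi$. We may suppose that $\xi=\chi(u)$ for some $u\in\bF_p^\times$. Put
\[
Y=\frac{N}{gp^{1/3}},
\]
so that the error term in Theorem \ref{thm:main} is $O(NY^{-\frac35})$. The theorem is trivial for bounded $Y$, so we assume that $Y$ exceeds a large absolute constant. Then $p$ is large as well, since $Y\leq p^{\frac23}$.

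If $Y>p^{\frac15}$, we apply \eqref{eq:PV} to $\chi,\chi^2,\dots,\chi^{d-1}$. By orthogonality, the number to be estimated is at most
\[
\frac Nd+O(gp^{\frac12}\log p)\leq\frac N2+O(Np^{-\frac1{30}}\log p)\leq\frac34N.
\]

Now suppose that $Y\leq p^{\frac15}$. Take
\[
t=\Big\lfloor\frac d2\Big\rfloor\frac{p-1}{d},\qquad \zeta=u^t,\qquad k=\lfloor Y^{\frac35}\rfloor,\qquad E=\lfloor(p/k)^{\frac13}\rfloor.
\]
If $\chi(f(n))=\xi$, then $f(n)/u$ is a non-zero $d$-th power, and so $f(n)^t=\zeta$. It therefore suffices to bound $N_\zeta$.

We have $\frac{p-1}3\leq t\leq\frac{p-1}2$. Since $3\leq k\leq p^{\frac3{25}}$, the inequalities $E\geq2k$ and $8k^2E^2\leq p$ hold for large $p$. Moreover,
\[
H\leq2gk^{\frac23}p^{\frac13}\leq2NY^{-\frac35}\leq p.
\]
Thus \eqref{eq:conditions} is satisfied. Each of the last three terms in \eqref{eq:basic} is $O(NY^{-\frac35})$, and Theorem \ref{thm:main} follows.

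\begin{proof}[Proof of Corollary $\ref{coro:Legendre}$]
Write $f=f_1^2f_2$ with $f_2$ squarefree and non-constant. Apart from at most $\min\{g,N\}\leq g^{\frac35}N^{\frac25}$ values of $n\in I$, we have $\chi_2(f(n))=\chi_2(f_2(n))=\pm1$. By Theorem \ref{thm:main} for $f_2$, each sign occurs at most $\frac34N+O(g^{\frac35}N^{\frac25}p^{\frac15})$ times. The opposite sign therefore occurs at least $\frac14N-O(g^{\frac35}N^{\frac25}p^{\frac15})$ times. Both assertions follow.
\end{proof}

\begin{remark}\label{rem:limit}
Suppose that $U_h$ and $V_{hE}$ are replaced by spaces of the same shape occupying proportions $\theta_1$ and $\theta_2$ of $R$. The count \eqref{eq:dimG} then tolerates a proportion about $\theta_1\theta_2$ of exceptions. On the other hand, $\Psi$ cannot be injective unless $\theta_1+\theta_2\leq1$. This is the source of the constant $\frac14$.
\end{remark}

\section{Applications: Proofs of Theorems \ref{thm:bilinear} and \ref{thm:multiplicative}}\label{sec:applications}

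\subsection{Proof of Theorem \ref{thm:bilinear}}
By Cauchy's inequality,
\[
|\cB|^2\leq\|\boldsymbol\beta\|_2^2\sum_{m,m'\in\cM}|\alpha_m\alpha_{m'}|\,\Big|\sum_{n\in I}\chi_2\big(f(mn)f(m'n)\big)\Big|.
\]
The polynomials $f(mX)$ and $f(m'X)$ are squarefree. Their product is a constant multiple of a square only if they have the same roots, that is, only if multiplication by $m'/m$ permutes the roots of $f$. As $f$ has a non-zero root, there are at most $g$ such ratios. The corresponding pairs contribute at most $gN\|\boldsymbol\alpha\|_2^2$ to the double sum. By Corollary \ref{coro:Legendre}, the other pairs contribute at most
\[
|\cM|\,\|\boldsymbol\alpha\|_2^2\Big\{\frac N2+O\big(g^{\frac35}N^{\frac25}p^{\frac15}\big)\Big\}.
\]
This proves the theorem.

\subsection{Proof of Theorem \ref{thm:multiplicative}}
We use the method of K\'atai \cite{Kat86}, see also Bourgain, Sarnak and Ziegler \cite{BSZ13}, with the primes arranged in short blocks so that no constant factor is lost.

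Fix $0<\eta<1$. By the prime number theorem, there is $Q_0=Q_0(\eta,g)$ such that $(Q,(1+\eta)Q]$ contains at least $g/\eta$ primes whenever $Q\geq Q_0$. Put $Q_j=(1+\eta)^jQ_0$, and let $\cP_j$ be the set of primes in $(Q_{j-1},Q_j]$. Choose $j_0$ so large that $\cP=\bigcup_{1\leq j\leq j_0}\cP_j$ satisfies
\[
L=\sum_{\ell\in\cP}\frac1\ell\geq\eta^{-2}.
\]
Assume that $N/p^{\frac13}$ is sufficiently large in terms of $\eta$ and $g$. In particular, $p\geq N>Q_{j_0}$.

Let $\Sigma$ be the sum in the theorem, and let $\omega(n)$ count the primes of $\cP$ dividing $n$. The Tur\'an--Kubilius inequality gives $\sum_{n\leq N}(\omega(n)-L)^2\ll LN$, whence
\[
L\Sigma=\sum_{\ell\in\cP}\sum_{n\leq N/\ell}\nu(\ell n)\chi_2(f(\ell n))+O(L^{\frac12}N).
\]
Replacing $\nu(\ell n)$ by $\nu(\ell)\nu(n)$ affects only the terms with $\ell\mid n$, and costs $O(N)$. For $\ell\in\cP_j$ we shorten the inner sum to $n\leq N/Q_j$, at a total cost $O(\eta LN)$. Thus
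\[
L\Sigma=\sum_{1\leq j\leq j_0}\ \sum_{\ell\in\cP_j}\sum_{n\leq N/Q_j}\nu(\ell)\nu(n)\chi_2(f(\ell n))+O(\eta LN).
\]
By Theorem \ref{thm:bilinear} with $\cM=\cP_j$, the $j$-th term has absolute value at most
\[
\Big(\frac1{\sqrt2}+O(\eta)\Big)\frac{|\cP_j|N}{Q_j}\leq\Big(\frac1{\sqrt2}+O(\eta)\Big)N\sum_{\ell\in\cP_j}\frac1\ell.
\]
Summing over $j$ gives $|\Sigma|\leq(\frac1{\sqrt2}+O(\eta))N$, with an absolute implied constant. It remains to take $\eta$ small in terms of $\varepsilon$.

\end{document}
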